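\documentclass{amsart}

\usepackage{amssymb}
\usepackage[english]{babel}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\aff}{\operatorname{aff}}
\newcommand{\loc}{_{\rm loc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tm}{T_{\max}}
\newcommand{\Tc}{T_{\rm c}}

\begin{document}

\title{Partial regularity for $u_t=\Delta u+e^u$ beyond the blow-up time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider limits of smooth solutions of $u_t=\Delta u+e^u$ in dimension
$N\geq3$, under a local $L^2$ bound on the solutions and their gradients.
We prove that such a limit is smooth outside a closed set whose time slices all
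have dimension at most $N-3$. This bound is optimal, and no symmetry is
assumed. It applies to the minimal continuation of a solution after blow-up.
In particular, blow-up on a set of dimension larger than $N-3$ is always
complete.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $N\geq3$, let $\Omega\subset\RR^N$ be a smooth bounded domain, and let
$\lambda>0$. Given $u_0\in L^\infty(\Omega)$, $u_0\geq0$, the ignition model
(see \cite{BebEbe:89})
\begin{equation}\label{dir}
u_t=\Delta u+\lambda e^u\quad\mbox{in $\Omega$,}\qquad
u=0\quad\mbox{on $\partial\Omega$,}\qquad u(0)=u_0,
\end{equation}
has a classical solution on a maximal interval $(0,\Tm)$. Following Baras and
Cohen~\cite{BarCoh:87}, one extends it by its \emph{minimal continuation} $U$,
the smallest $[0,\infty]$-valued solution of
\begin{equation}\label{duh}
U(t)=S(t)u_0+\lambda\int_0^tS(t-t')\,e^{U(t')}\,dt',
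\end{equation}
where $S$ is the Dirichlet heat semigroup. Let $\Tc\geq\Tm$ be the supremum of
the times $T$ such that $U<\infty$ a.e.\ in $\Omega\times(0,T)$. Blow-up is
called \emph{complete} if $\Tc=\Tm<\infty$.

Incomplete blow-up does occur; see Lacey and Tzanetis~\cite{LacTze:93} and Fila
and Pol\'a\v cik~\cite{FilPol:99}. One is thus led to ask how large the singular
set of $U$ in $\Omega\times(0,\Tc)$ can be. The same question arises for the
threshold solutions of Ni, Sacks, and Tavantzis~\cite{NiSacTav:84}, which are
increasing limits of global classical solutions. The radial case has been
studied in detail by intersection comparison \cite{FilMatPol:05,GalVaz:97}. For
the supercritical power $u^p$ in a convex domain, Chou, Du, and
Zheng~\cite{ChoDuZhe:07} bounded the parabolic dimension of the singular set of
threshold solutions by $N-\frac4{p-1}$, a number which tends to $N$ as
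$p\to\infty$. Partial regularity for $-\Delta u=e^u$ was studied by
Da~Lio~\cite{DaL:08} for stationary solutions in dimension three, and by
Wang~\cite{Wan:12} for stable solutions. For general nonradial solutions of
\eqref{dir}, we know of no earlier bound on the singular set.

We answer the question by means of a local estimate for
\begin{equation}\label{eq}
u_t=\Delta u+e^u.
\end{equation}
The parameter $\lambda$ has been removed by adding $\log\lambda$ to $u$. For
$z=(x,t)$, write $Q_r(z)=B_r(x)\times(t-r^2,t+r^2)$, and let $Q_r=Q_r(0)$. These
cylinders are the balls of the parabolic metric, in which $\RR^N\times\RR$ has
dimension $N+2$.

\begin{theorem}\label{thm1}
Let $u$ be a smooth solution of \eqref{eq} in $Q_2$ such that
\begin{equation}\label{hyp}
\iint_{Q_2}\big(u^2+|\nabla u|^2\big)\leq M.
\end{equation}
Then, for every $\eps>0$, $t\in(-1,1)$ and $r\in(0,1)$,
\begin{equation}\label{vol}
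\Big|\Big\{x\in B_1:\ \sup_{Q_r(x,t)}e^u>r^{-2}\Big\}\Big|
\leq C(N,M,\eps)\,r^{3-\eps}.
\end{equation}
In particular,
\begin{equation}\label{int}
\sup_{|t|<1}\int_{B_1}e^{qu(x,t)}\,dx\leq C(N,M,q)
\quad\mbox{for every $0<q<3/2$.}
\end{equation}
\end{theorem}

Passing to the limit in \eqref{vol}, we obtain partial regularity. Dimension
always means Hausdorff dimension.

\begin{theorem}\label{thm2}
Let $(u_k)$ be smooth solutions of \eqref{eq} in an open set
$\mathcal O\subset\RR^N\times\RR$, with $(u_k)$ and $(\nabla u_k)$ bounded in
$L^2\loc(\mathcal O)$. There exist a relatively closed set
$\Sigma\subset\mathcal O$ and a distributional solution $u$ of \eqref{eq} in
$\mathcal O$ such that, along a subsequence,
\begin{itemize}
\item[(i)] $u_k\to u$ in $C^\infty\loc(\mathcal O\setminus\Sigma)$, and
$e^{u_k}\to e^u$ in $L^q\loc(\mathcal O)$ for $1\leq q<3/2$;
\item[(ii)] for every $t$, the slice $\Sigma_t=\{x:(x,t)\in\Sigma\}$ has
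dimension at most $N-3$, and $\Sigma$ has parabolic dimension at most $N-1$;
\item[(iii)] if $N=3$, then every slice $\Sigma_t$ is locally finite in
$\{x:(x,t)\in\mathcal O\}$.
\end{itemize}
\end{theorem}

\begin{remark}
The numbers $N-3$, $N-1$ and $3/2$ cannot be improved. Let $W$ be a smooth radial
solution of $-\Delta W=e^W$ in $\RR^3$. It is classical that
$W(\xi)+2\log|\xi|\to\log2$ as $|\xi|\to\infty$, and hence
$|\nabla W(\xi)|\leq C/|\xi|$. With $\xi=(x_1,x_2,x_3)$, the functions
$u_k(x,t)=W(k\xi)+2\log k$ satisfy the assumptions of Theorem~\ref{thm2}. They
converge to $u=\log(2/|\xi|^2)$, which is singular on $\{\xi=0\}$, and
$e^{3u/2}\notin L^1\loc$.
\end{remark}

The proof of Theorem~\ref{thm1} uses the weighted energy of Giga and
Kohn~\cite{GigKoh:85,GigKoh:89} and the covering argument of Cheeger and
Naber~\cite{CheNab:13}. For the exponential, the energy contains a term which is
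linear in $u$ and unbounded below. As a result, it only gives a bound of order
$|\log r|$ for the rescaled Dirichlet integral at scale $r$, and this is not
enough to extract self-similar limits. One must also exclude concentration in
codimension two, modeled on the planar bubbles of Brezis and
Merle~\cite{BreMer:91}. Both points are handled by Proposition~\ref{gap}. It
rests on a Pohozaev identity in two of the $N$ variables, and it requires no
bound on the rescaled Dirichlet integral.

Returning to \eqref{dir}, we have:

\begin{corollary}\label{cor1}
The minimal continuation $U$ is smooth in $\Omega\times(0,\Tc)$ outside a
relatively closed set $\Sigma$ which satisfies {\rm(ii)} and {\rm(iii)}.
\end{corollary}

The same holds for any limit of nonnegative classical solutions with uniformly
bounded initial data, and so for the threshold solutions of \cite{NiSacTav:84};
see Remark~\ref{rem2}. All these statements concern interior points. We make no
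claim about weak solutions which are not limits of smooth ones.

If $\Tm<\Tc$, then every blow-up point in $\Omega$ belongs to $\Sigma_{\Tm}$.
Corollary~\ref{cor1} therefore contains the following criterion:

\begin{corollary}\label{cor2}
Assume that $\Tm<\infty$, and let $B$ be the set of blow-up points in $\Omega$.
If $B$ has dimension larger than $N-3$, or if $N=3$ and $B$ has an accumulation
point in $\Omega$, then the blow-up is complete.
\end{corollary}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Proof of Theorem~\ref{thm1}}

In this section $u$ is as in Theorem~\ref{thm1}. Constants, including those in
$O(\cdot)$, depend only on $N$ and $M$ unless otherwise indicated. Testing
\eqref{eq} against a cut-off function gives
\begin{equation}\label{mass}
\int_{-3}^3\int_{B_{7/4}}e^u\leq C.
\end{equation}
Fix $\varphi\in C_0^\infty(B_{7/4})$ with $0\leq\varphi\leq1$ and $\varphi=1$ on
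$B_{3/2}$. Set
\[
G_\tau(x)=(4\pi\tau)^{-N/2}e^{-|x|^2/(4\tau)},\qquad
d\gamma_b=G_{1/b}(y)\,dy,\qquad \gamma=\gamma_1,
\]
and
\[
Z=B_{5/4}\times(-2,2),\qquad Z_0=B_{5/4}\times(-\tfrac32,\tfrac32).
\]
Given a center $z_0=(x_0,t_0)\in Z$ and $s\geq0$, we write $\tau=e^{-s}$ and
\[
w(y,s)=u(x_0+\sqrt\tau\,y,\,t_0-\tau)-s,\qquad
\zeta(y,s)=\varphi(x_0+\sqrt\tau\,y).
\]
Equation \eqref{eq} becomes
\begin{equation}\label{w}
w_s=\Delta w-\tfrac12\,y\cdot\nabla w+e^w-1.
\end{equation}
We shall follow the quantities
\begin{gather*}
a(s)=\int w\,\zeta^2\,d\gamma,\qquad m(s)=\int e^w\zeta^2\,d\gamma,\qquad
D(s)=\int|\nabla w|^2\zeta^2\,d\gamma,\\
E(s)=\tfrac12D(s)-m(s)+a(s),\qquad I(s)=\int w_s^2\,\zeta^2\,d\gamma.
\end{gather*}
The center is shown as a subscript when needed.

The derivatives $\nabla\zeta$ and $\zeta_s$ are uniformly bounded, and they
vanish outside $A_s=\{y:\frac32\leq|x_0+\sqrt\tau\,y|\leq\frac74\}$. All errors
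caused by the cut-off will be controlled by
\[
R(s)=e^{-s}+\int_{A_s}(1+|y|^2)\big(1+w^2+|\nabla w|^2+e^w\big)\,d\gamma.
\]
We have $\zeta=1$ for $|y|\leq e^{s/2}/4$, and $e^{s/2}/4\leq|y|\leq3e^{s/2}$ on
$A_s$. Thus $1-\int\zeta^2\,d\gamma\leq Ce^{-s}$, and the Gaussian factor on
$A_s$ is smaller than any power of $\tau$. By \eqref{hyp} and \eqref{mass},
\begin{equation}\label{R}
\int_s^\infty R\leq Ce^{-s}\quad\mbox{for all $s\geq0$.}
\end{equation}

Our first lemma collects what the Giga--Kohn energy and Jensen's inequality give
in this setting.

\begin{lemma}\label{basic}
For every center $z_0\in Z$ and every $s\geq1$,
\begin{gather}
E(s)+\tfrac12\int_1^sI\leq C,\label{mono}\\
-s-C\leq a(s)\leq Ce^{-s},\qquad \int_1^sm\leq s+C,\label{jensen}\\
a(s)+s=u(z_0)-\int_s^\infty m+O(1).\label{repr}
\end{gather}
Moreover, if $I(s)+R(s)\leq1$, then $D(s)\leq Cs$.
\end{lemma}

\begin{proof}
Using \eqref{w} and integrating by parts, we find
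\[
E'=-I-2\int w_s\,\zeta\,\nabla\zeta\cdot\nabla w\,d\gamma+O(R)
\leq-\tfrac12I+CR,
\]
as well as
\begin{equation}\label{aprime}
\int w_s\zeta^2\,d\gamma=m-1+O(R),\qquad a'=m-1+O(R).
\end{equation}
By \eqref{hyp}, there is $s_1\in(0,1)$ with $D(s_1)+|a(s_1)|\leq C$. Integrating
from $s_1$ to $s$, we get \eqref{mono} and $a(s)\geq-s-C$. Since $u$ is smooth,
$a(s)+s\to u(z_0)$ as $s\to\infty$, and \eqref{repr} follows.

By Jensen's inequality,
\[
e^a\leq\int e^{w\zeta^2}d\gamma
\leq\int\big(\zeta^2e^w+1-\zeta^2\big)\,d\gamma\leq m+CR.
\]
Hence $a'\geq a-C_0R$ for some constant $C_0>0$, and the function
$\tilde a(s)=a(s)-C_0\int_s^\infty R$ satisfies $\tilde a'\geq\tilde a$. If
$\tilde a$ were positive somewhere, it would remain positive, whereas
$a(s)\to-\infty$. Therefore $a(s)\leq Ce^{-s}$. The bound on $\int_1^sm$ now
follows by integrating \eqref{aprime}.

Finally, if $I(s)+R(s)\leq1$, then $m(s)\leq C$ by \eqref{aprime}, and so
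$D=2(E+m-a)\leq Cs$.
\end{proof}

The energy tends to $-\infty$ at every center. Near a point where $u$ is large,
however, one can choose a center at which it stays bounded down to a small scale.

\begin{lemma}\label{peak}
There exist $r_0,K>0$ with the following property. If $0<r\leq r_0$,
$z_*\in B_{9/8}\times(-\frac54,\frac54)$ and $r^2e^{u(z_*)}\geq(\log r)^2$, then
there is $z_0\in Q_r(z_*)\subset Z_0$ such that
\begin{equation}\label{diss}
\int_1^{2|\log r|}I_{z_0}(s)\,ds\leq K.
\end{equation}
\end{lemma}

\begin{proof}
Let $d(z)$ be the parabolic distance from $z$ to $z_*$, and let $z_0$ maximize
$(r-d)^4e^u$ in $Q_r(z_*)$. Put
\[
\ell=\tfrac12\big(r-d(z_0)\big),\qquad s_0=u(z_0),\qquad\sigma=e^{-s_0/2}.
\]
Then $e^u\leq16\sigma^{-2}$ in $Q_\ell(z_0)$. Also
$(2\ell)^4\sigma^{-2}\geq r^2(\log r)^2$, so that, for $r_0$ small,
\begin{equation}\label{ratio}
\frac\ell\sigma\geq\frac{r\,|\log r|}{4\ell}\geq\frac{|\log\ell|}4\geq1.
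\end{equation}

\noindent
\textbf{Claim.} $\int_{s_0}^\infty m_{z_0}\leq C$.

\smallskip
In the original variables, this integral equals
\[
\int_0^{\sigma^2}\!\!\int e^{u(x,t_0-\tau)}\varphi^2(x)\,
G_\tau(x-x_0)\,dx\,d\tau.
\]
The region $|x-x_0|<\ell$ contributes at most $16$. For $|x-x_0|\geq\ell$ and
$\tau\leq\sigma^2$, we have by \eqref{ratio}
\[
\frac{G_\tau(x-x_0)}{G_{\tau+\ell^2}(x-x_0)}
\leq\Big(\frac{2\ell^2}\tau\Big)^{N/2}e^{-\ell^2/(8\tau)}
\leq\frac{C\tau}{\ell^2}\leq\frac C{(\log\ell)^2}.
\]
The kernel $G_{\tau+\ell^2}$ is the one attached to the center
$z'=(x_0,t_0+\ell^2)$. By \eqref{jensen}, the remaining region contributes at most
\[
\frac C{(\log\ell)^2}\int_1^{2|\log\ell|}m_{z'}\leq C.
\]
This proves the claim.

\smallskip
By the claim and \eqref{repr}, there is $s\in(s_0,s_0+1)$ with $m(s)\leq C$ and
$a(s)\geq-C$. Thus $E(s)\geq-C$, and \eqref{mono} gives $\int_1^{s_0}I\leq C$.
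Since $\sigma\leq\ell\leq r$, we have $s_0\geq2|\log r|$.
\end{proof}

We come to the main step: a solution cannot be almost self-similar and, at the
same time, almost invariant in $N-2$ directions. The existence of $u$ after time
$t_0$ is essential here, as the example $u=-\log(t_0-t)$ shows. For a subspace
$V\subset\RR^N$, let $\nabla_V$ denote the component of the gradient along $V$.

\begin{proposition}\label{gap}
There exists $\kappa=\kappa(N,M)\in(0,1)$ such that, for every center
$z_0\in Z_0$, every $s\geq1$ and every subspace $V$ of dimension $N-2$,
\begin{equation}\label{gapineq}
I(s)+R(s)+\int(1+|y|^2)\,|\nabla_Vw|^2\zeta^2\,d\gamma_{1+\kappa}\geq\kappa.
\end{equation}
\end{proposition}

\begin{proof}
Suppose that \eqref{gapineq} fails along a sequence of solutions, centers, times
and subspaces, with $\kappa\to0$. We omit the index. Since $e^{-s}\leq R<\kappa$,
we have $s\to\infty$, and eventually $\zeta=1$ on any given ball. After a
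rotation in $y$, we may assume that $V$ is fixed. Let $y'$ be the orthogonal
projection of $y$ onto the plane $V^\perp$.

\smallskip
\noindent
\textbf{Step 1.} $\nabla w\to0$ in $L^2\loc(\RR^N\setminus V)$.

\smallskip
Put $b=1+\kappa$ and $\langle f\rangle=\int f\zeta^2\,d\gamma_b$, and define
\[
\mathcal L=\Delta-\frac b2\,y\cdot\nabla,\qquad H=\frac b2|y'|^2-2,\qquad
J=\big\langle|y'|^2|\nabla w|^2\big\rangle^{1/2}.
\]
Note that $\gamma_b\leq C\gamma$ and $\langle H^2\rangle\leq4$. By \eqref{w},
\[
g:=\mathcal Lw+e^w-1=w_s-\frac\kappa2\,y\cdot\nabla w.
\]
As $|y\cdot\nabla w|\leq|y'||\nabla w|+|y||\nabla_Vw|$, our assumption implies
\begin{equation}\label{g}
\langle g^2\rangle^{1/2}\leq C\sqrt\kappa+\kappa J.
\end{equation}
For smooth $f$ with compact support,
$\int y'\cdot\nabla f\,d\gamma_b=\int fH\,d\gamma_b$. With this formula and the
relation $\nabla H=by'$, integration by parts yields
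\begin{align*}
\langle\mathcal Lw\;y'\cdot\nabla w\rangle
&=-\big\langle|\nabla_{V^\perp}w|^2\big\rangle
-\tfrac12\big\langle|\nabla w|^2H\big\rangle+O(R)\\
&=\big\langle|\nabla_Vw|^2\big\rangle-\tfrac b4J^2+O(R),\\
\langle(e^w-1)\,y'\cdot\nabla w\rangle
&=\langle e^wH\rangle-\langle y'\cdot\nabla w\rangle+O(R),\\
\langle gH\rangle
&=\langle e^wH\rangle-b\,\langle y'\cdot\nabla w\rangle+O(R).
\end{align*}
The unweighted term $\langle|\nabla_{V^\perp}w|^2\rangle$ has cancelled because
$V^\perp$ is two-dimensional. Eliminating $\langle e^wH\rangle$, we obtain
\begin{equation}\label{poho}
\frac b4J^2=\big\langle|\nabla_Vw|^2\big\rangle
+\big\langle g\,(H-y'\cdot\nabla w)\big\rangle
+\kappa\,\langle y'\cdot\nabla w\rangle+O(R).
\end{equation}
By \eqref{g} and \eqref{poho},
\[
\tfrac14J^2\leq C\kappa+(C\sqrt\kappa+\kappa J)(2+J)+\kappa J.
\]
Hence $J\to0$, which proves Step~1.

\smallskip
\noindent
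\textbf{Step 2.} $w^-=\max\{-w,0\}\to0$ in $L^2\loc(\RR^N\setminus V)$.

\smallskip
Let $B\subset\subset\RR^N\setminus V$ be a ball, and let $c$ be the average of
$w$ on $B$. By Step~1, $w-c\to0$ in $H^1(B)$, and
\[
f:=\Delta w+e^w-1=w_s+\tfrac12\,y\cdot\nabla w\to0\quad\mbox{in $L^2(B)$.}
\]
Fix $\eta>0$ and $\psi\in C_0^\infty(B)$ with $\psi\geq0$ and $\int\psi=1$. The
function $\chi=(1-|w-c|/\eta)^+$ tends to $1$ in $H^1(B)$, and it vanishes where
$w\geq c+\eta$. Therefore
\[
e^{c+\eta}\geq\int e^w\psi\chi
=\int(1+f)\,\psi\chi+\int\nabla w\cdot\nabla(\psi\chi)\longrightarrow1.
\]
Since $\eta$ is arbitrary, $\liminf c\geq0$, and Step~2 follows.

\smallskip
\noindent
\textbf{Step 3.} $h=\zeta w^-$ converges weakly to $0$ in $L^2(\gamma)$.

\smallskip
Let $\|\cdot\|$ be the norm of $L^2(\gamma)$. Multiplying \eqref{w} by
$\zeta^2w^-$, we get
\[
\|\nabla h\|^2=\int(w_s+1-e^w)\,\zeta^2w^-\,d\gamma+O(R)\leq2\|h\|+C.
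\]
By Step~2, $h$ is bounded in $L^2$ on a fixed ball. The Gaussian Poincar\'e
inequality then gives $\|h\|\leq C(\|\nabla h\|+1)$. Thus $\|h\|$ is bounded,
and Step~2 identifies the weak limit.

\smallskip
\noindent
\textbf{Step 4.} Conclusion.

\smallskip
We look at the same time slice from a later center. Let
$\tilde z=(x_0,t_0+\tau/2)\in Z$ and $\tilde s=s-\log\frac32$. Then
\[
a_{\tilde z}(\tilde s)=\int\big(w+\log\tfrac32\big)\zeta^2\,d\gamma_{2/3}
\geq\log\tfrac32\int\zeta^2\,d\gamma_{2/3}-\int h\,d\gamma_{2/3}.
\]
The density $d\gamma_{2/3}/d\gamma$ is a multiple of $e^{|y|^2/12}$, which
belongs to $L^2(\gamma)$. By Step~3,
$\liminf a_{\tilde z}(\tilde s)\geq\log\frac32>0$. On the other hand,
$a_{\tilde z}(\tilde s)\leq Ce^{-\tilde s}\to0$ by \eqref{jensen}. This is a
contradiction.
\end{proof}

Invariant directions are produced by comparing different centers, as in the
cone-splitting principle of \cite{CheNab:13}. For $0<\rho\leq\frac14$, set
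\[
P(z,\rho)=\int_{\{\rho^2/4<e^{-s}<4\rho^2\}}I_z(s)\,ds.
\]
The intervals of integration lie in $(1,\infty)$. They are disjoint for radii
whose ratio is at least $4$.

\begin{lemma}\label{split}
For every $\alpha\in(0,1)$ there is $\delta=\delta(N,M,\alpha)>0$, and for every
$L\geq2$ there is $\delta'=\delta'(N,M,\alpha,L)\in(0,\min\{\delta,\frac14\}]$,
with the following property. Let $0<\rho\leq\delta'$, and let
$z_i=(x_i,t_i)\in Z_0$, $0\leq i\leq N-2$, satisfy for all $i\geq1$
\begin{gather*}
|x_i-x_0|\leq L\rho,\qquad|t_i-t_0|\leq\delta'\rho^2/|\log\rho|,\\
\dist\big(x_i,\aff\{x_0,\dots,x_{i-1}\}\big)\geq\alpha\max\{\rho,|x_i-x_0|\}.
\end{gather*}
Then either $P(z_0,\rho)>\delta$, or $P(z_i,\rho)>\delta'$ for some $i\geq1$.
\end{lemma}

\begin{proof}
Assume that the conclusion fails. Let $\kappa$ be given by
Proposition~\ref{gap}; we take $\delta\leq\kappa/4$ small. In the original
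variables, the function $w_s$ associated with the center $z_i$ is
\[
Y_i=(t_i-t)\,u_t-\tfrac12(x-x_i)\cdot\nabla u-1.
\]
By Chebyshev's inequality and \eqref{R}, there is
$\tau=e^{-s}\in(\rho^2,2\rho^2)$ such that, at the time $t=t_0-\tau$,
\[
I_{z_0}(s)+R_{z_0}(s)\leq C\delta,\qquad
\int Y_i^2\varphi^2\,G_{t_i-t}(x-x_i)\,dx\leq C\delta'\quad(i\geq1).
\]
From now on we work at this time, in the variables attached to $z_0$. Put
\[
y_i=\frac{x_i-x_0}{\sqrt\tau},\qquad\theta_i=\frac{t_i-t_0}\tau,\qquad
\|f\|_*^2=\int(1+|y|^2)\,|f|^2\zeta^2\,d\gamma_{1+\kappa}.
\]
Since $|y_i|\leq L$ and $|\theta_i|\leq\delta'/|\log\rho|\leq\kappa/4$, we have
\[
(1+|y|^2)\,e^{-(1+\kappa)|y|^2/4}\leq C_L\,e^{-|y-y_i|^2/(4(1+\theta_i))}.
\]
Also $(1+|y|^2)^2\,d\gamma_{1+\kappa}\leq C\,d\gamma$. Consequently,
$\|Y_0\|_*^2\leq C\delta$, and $\|Y_i\|_*^2\leq C_L\delta'$ for $i\geq1$.
Moreover, $\tau u_t=w_s+\frac12y\cdot\nabla w+1$, so the last assertion of
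Lemma~\ref{basic} gives $\|\tau u_t\|_*^2\leq C|\log\rho|$. From the identity
\[
\tfrac12\,y_i\cdot\nabla w=Y_i-Y_0-\theta_i\,\tau u_t
\]
we deduce that $\|y_i\cdot\nabla w\|_*^2\leq C\delta+C_L\delta'$.

Let $V$ be the span of $y_1,\dots,y_{N-2}$. We have $|y_i|\geq\alpha/\sqrt2$, and
each unit vector $y_i/|y_i|$ is at distance at least $\alpha$ from the span of
the preceding ones. Hence $\dim V=N-2$ and
$|\nabla_Vw|\leq C_\alpha\sum_i|y_i\cdot\nabla w|$, with $C_\alpha$ independent
of $L$. The left-hand side of \eqref{gapineq} is thus at most
$C_\alpha(\delta+C_L\delta')$. Choosing first $\delta$ and then $\delta'$ small,
we contradict Proposition~\ref{gap}.
\end{proof}

\begin{proof}[Proof of \eqref{vol} and \eqref{int}]
Let $\beta\in(0,\frac14]$, to be chosen in terms of $N$ and $\eps$. Let $\delta'$
be given by Lemma~\ref{split} with $\alpha=2\beta$ and $L=2$. We may assume that
$r$ is small in terms of $N$, $M$ and $\eps$. Denote by $F$ the set in
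\eqref{vol}, and put $r_1=r(\log r)^2$.

If $x\in F$, then $r_1^2e^u>(\log r)^4\geq(\log r_1)^2$ at some point of
$Q_r(x,t)$. Lemma~\ref{peak} provides a center $z(x)\in Q_{2r_1}(x,t)\cap Z_0$
such that
\[
\int_1^{2|\log r_1|}I_{z(x)}\leq K.
\]
Let $n$ be the largest integer with $\beta^n\geq r_1|\log r_1|$. The time
coordinates of any two of these centers differ by at most $8r_1^2$. For $r$ small
and $1\leq j\leq n$,
\[
8r_1^2\leq\frac{8\beta^{2j}}{(\log r_1)^2}
\leq\frac{\delta'\beta^{2j}}{|\log\beta^j|},
\]
so the condition on the times in Lemma~\ref{split} holds with $\rho=\beta^j$.

Call $j\in\{0,\dots,n-1\}$ \emph{bad} for $x$ if $\beta^j>\delta'$ or
$P(z(x),\beta^j)>\delta'$. Each $x\in F$ has at most $n_0$ bad indices, where
$n_0$ depends only on $K$, $\beta$ and $\delta'$. There are thus at most
$(n+1)^{n_0}$ possible sets of bad indices. Fix one of them, say $\mathcal B$.
Let $X$ be the set of space coordinates of the centers $z(x)$, as $x$ runs over
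the points of $F$ whose set of bad indices is $\mathcal B$.

If $j\notin\mathcal B$, then the part of $X$ in any ball of radius $\beta^j$ lies
within distance $4\beta^{j+1}$ of an affine subspace of dimension $N-3$.
Otherwise we could choose successively $N-1$ centers violating
Lemma~\ref{split}. This part of $X$ is therefore covered by $c_N\beta^{3-N}$
balls of radius $\beta^{j+1}$, where $c_N\geq1$ depends only on $N$. If
$j\in\mathcal B$, we use the trivial bound $c_N\beta^{-N}$. By induction, $X$ is
covered by $c_N^{n+1}\beta^{(3-N)n-3n_0}$ balls of radius $\beta^n$.

Since $2r_1\leq\beta^n$, summing over $\mathcal B$ gives
\[
|F|\leq C\beta^{-3n_0}(n+1)^{n_0}\,c_N^n\,\beta^{3n}.
\]
Choose $\beta$ so that $c_N\leq\beta^{-\eps/2}$. As $n\leq|\log r|$ and
$r\leq\beta^n\leq\beta^{-1}r|\log r|^3$, we obtain \eqref{vol}.

In particular, for $\Lambda>1$, the set $\{x\in B_1:e^{u(x,t)}>\Lambda\}$ has
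measure at most $C_\eps\Lambda^{-(3-\eps)/2}$. This gives \eqref{int}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Proof of Theorem~\ref{thm2}}

Fix a countable base of open cylinders $Q\subset\subset\mathcal O$. After passing
to a subsequence, $\sup_Qu_k$ has a limit in $[-\infty,\infty]$ for each of them.
Let $\Sigma$ be the set of points $z$ such that this limit is $+\infty$ whenever
$z\in Q$. Then $\Sigma$ is relatively closed, and $(u_k)$ is locally bounded from
above outside $\Sigma$. For every $z\in\Sigma$ there are points $z_k^*\to z$ with
$u_k(z_k^*)\to\infty$.

Equation \eqref{eq} is invariant under translations and under the scaling
$u\mapsto u(\rho x,\rho^2t)+2\log\rho$. When proving a local statement, we may
therefore assume that $Q_2\subset\subset\mathcal O$ and that all the $u_k$
satisfy \eqref{hyp}.

\begin{proof}[Proof of {\rm(i)} and {\rm(ii)}]
If $Q_r(x,t)$ meets $\Sigma$, then $\sup_{Q_r(x,t)}u_k\to\infty$. By \eqref{vol}
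and Fatou's lemma,
\[
\big|\{x\in B_1:Q_r(x,t)\cap\Sigma\neq\emptyset\}\big|\leq C_\eps r^{3-\eps}
\quad\mbox{for $|t|<1$.}
\]
Thus $\Sigma_t\cap B_{1/2}$ is covered by $C_\eps r^{3-N-\eps}$ balls of radius
$r$. Integrating in $t$, we see that $\Sigma\cap Q_{1/2}$ is covered by
$C_\eps r^{1-N-\eps}$ cylinders of radius $r$. This proves (ii).

Outside $\Sigma$, the functions $e^{u_k}$ are locally uniformly bounded, and
$(u_k)$ is bounded in $L^2\loc$. Interior parabolic estimates give a subsequence
converging in $C^\infty\loc(\mathcal O\setminus\Sigma)$ to some $u$. Since
$\Sigma$ is negligible, $u_k\to u$ a.e.\ and in $L^1\loc(\mathcal O)$. By
\eqref{int} and Vitali's theorem, $e^{u_k}\to e^u$ in $L^q\loc(\mathcal O)$ for
$1\leq q<3/2$. Hence $u$ solves \eqref{eq} in all of $\mathcal O$.
\end{proof}

\begin{proof}[Proof of {\rm(iii)}]
Let $N=3$. Given $z\in\Sigma\cap Q_1$, apply Lemma~\ref{peak} to $u_k$ at
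$z_k^*$, with $r=e^{-u_k(z_k^*)/4}$. We obtain centers $z_k\to z$ and numbers
$s_k\to\infty$ such that
\begin{equation}\label{lim}
\int_1^{s_k}I_{z_k}\leq K,
\end{equation}
where $I$ is computed for $u_k$.

Suppose that some slice has an accumulation point, which we take to be the
origin. Then $(0,0)\in\Sigma$, and there are points $(x^j,0)\in\Sigma$ with
$0<d_j=|x^j|\to0$. Let $\bar z_k\to(0,0)$ and $z_k^j\to(x^j,0)$ be centers as in
\eqref{lim}. Take $\delta$ from Lemma~\ref{split} with $\alpha=\frac12$. Fix an
integer $n>K/\delta$, and take $\delta'$ corresponding to $L=4^{n+1}$. We may
assume that $d_1\leq\delta'$ and $d_{j+1}\leq4^{-n}d_j$. Any two of the radii
\[
\rho_{j,i}=4^{-i}d_j,\qquad j\geq1,\quad1\leq i\leq n,
\]
then have ratio at least $4$.

Fix an integer $j_0>K/\delta'$, and let $k$ be large. By \eqref{lim} for
$\bar z_k$, there is $j\leq j_0$ such that $P(\bar z_k,\rho_{j,i})\leq\delta'$
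for all $i\leq n$. By \eqref{lim} for $z_k^j$, there is $i\leq n$ such that
$P(z_k^j,\rho_{j,i})\leq\delta$. Only finitely many pairs $(j,i)$ are involved.
So, for $k$ large, the centers $z_0=z_k^j$ and $z_1=\bar z_k$ satisfy the
assumptions of Lemma~\ref{split} with $\rho=\rho_{j,i}$. This is a contradiction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Proof of Corollary~\ref{cor1}}

We must show that $U$ is a limit of classical solutions to which
Theorem~\ref{thm2} applies. The approximation is obtained by the concave
transformation of Brezis, Cazenave, Martel, and
Ramiandrisoa~\cite{BreCazMarRam:96}; see also \cite{Mar:98}. For
$0<\eps\leq\frac12$ and $v\geq0$, set
\[
\Phi_\eps(v)=-\log\big(\eps+(1-\eps)e^{-v}\big).
\]

\begin{lemma}\label{approx}
The solution $u_\eps$ of \eqref{dir} with parameter
$\lambda_\eps=(1-\eps)\lambda$ and initial value $\Phi_\eps(u_0)$ is classical on
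$(0,\Tc)$. Moreover, $u_\eps\uparrow U$ on $\Omega\times(0,\Tc)$ as
$\eps\downarrow0$.
\end{lemma}

\begin{proof}
The function $\Phi=\Phi_\eps$ is increasing and concave, and
\[
0\leq\Phi(v)\leq\min\{v,|\log\eps|\},\qquad\Phi'(v)\,e^v=(1-\eps)\,e^{\Phi(v)}.
\]
Let $f_k=\min\{\lambda e^U,k\}$ and
$v_k(t)=S(t)u_0+\int_0^tS(t-t')f_k(t')\,dt'$. Then $v_k\leq U$, and by concavity
\[
(\partial_t-\Delta)\Phi(v_k)\geq\Phi'(v_k)f_k\geq\Phi'(U)f_k.
\]
By comparison and monotone convergence, for $t<\Tc$,
\[
\Phi(U(t))\geq S(t)\Phi(u_0)+\lambda_\eps\int_0^tS(t-t')\,e^{\Phi(U(t'))}\,dt'.
\]
Monotone iteration now shows that $u_\eps$ exists on $(0,\Tc)$, with
$0\leq u_\eps\leq\Phi(U)\leq|\log\eps|$. As $\eps\downarrow0$, the data increase,
so $u_\eps$ increases to a solution of \eqref{duh} on $(0,\Tc)$ which lies below
$U$. By minimality, this solution is $U$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor1}]
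Fix $t_1\in(0,\Tm)$ and $T\in(t_1,\Tc)$. Constants below are independent of
$\eps$. The functions $u_\eps$ are uniformly bounded on $(0,t_1]$, and hence
$u_\eps(t_1)$ is bounded in $H_0^1(\Omega)$. The energy
\[
\mathcal E=\tfrac12\int_\Omega|\nabla u_\eps|^2
-\lambda_\eps\int_\Omega e^{u_\eps}
\]
is nonincreasing, so $\mathcal E\leq C$ on $[t_1,\Tc)$. The function
$Y=\int_\Omega u_\eps^2$ then satisfies, for some $c>0$,
\begin{align*}
\tfrac12Y'&=\int_\Omega|\nabla u_\eps|^2-4\mathcal E
+\lambda_\eps\int_\Omega(u_\eps-4)\,e^{u_\eps}\\
&\geq\int_\Omega|\nabla u_\eps|^2+cY^2-C.
\end{align*}
Since $Y$ remains finite on $[t_1,\Tc)$, this inequality forces $Y\leq C_T$ on
$[t_1,T]$. Integrating it, we also get
$\int_{t_1}^T\int_\Omega|\nabla u_\eps|^2\leq C_T$. Theorem~\ref{thm2} thus
applies to $u_\eps+\log\lambda_\eps$ in $\mathcal O=\Omega\times(0,\Tc)$. By
Lemma~\ref{approx}, the limit is $U+\log\lambda$.
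\end{proof}

\begin{remark}\label{rem2}
Let $(u_k)$ be any sequence of classical solutions of \eqref{dir} on a common
interval $(0,T)$, with nonnegative initial values bounded in $L^\infty(\Omega)$.
These solutions are uniformly bounded for a short time. The computation above
then gives the $L^2\loc$ bounds required in Theorem~\ref{thm2}, whose conclusions
therefore hold for $u_k+\log\lambda$ in $\Omega\times(0,T)$.
\end{remark}

\end{document}
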